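\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Prob}{\mathbb{P}}
\begin{document}

\title{Ordering Time and Rigorous Finite-Size-Scaling Bounds in the
Zero-Temperature Kinetic Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper establishes finite-size-scaling bounds for the time-dependent
magnetisation distribution of the 2-D spin-flip kinetic Ising model,
quenched from infinite to zero temperature on a periodic $L\times L$
lattice. It is proved that at time $t$ the system is completely ordered
with probability at least $\frac12-C(L\log L/t^{1/2})^{1/5}$, for
$t\le L^4$. Complete order is thus attained, in asymptotically at least
half of all quenches, as soon as $t\gg L^2\log^2L$. It follows that the
growth exponent in any finite-size-scaling form of the distribution obeys
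$x\ge\frac12$. The proof uses no scaling hypothesis, continuum
approximation or initial bias. It applies to every positively associated
initial state that is invariant under a quarter turn, and within this
class both the weight $\frac12$ and the power $L^2$ are optimal.
\end{abstract}

\section{Introduction}

A ferromagnet that is cooled suddenly from its disordered phase breaks up
into domains, which then coarsen. For a non-conserved order parameter the
domain scale is believed to grow as $t^x$ with $x=\frac12$
\cite{LIFSHITZ,ALLEN,BRAY}. A sample of linear size $L$ should therefore
finish coarsening at times of order $L^2$. The numerical support for this
picture is extensive. For the standard example, the square-lattice Ising
model started from unbiased random spins, it has nevertheless resisted
derivation from the microscopic dynamics. Three lines of earlier work bear
on the problem.

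The first is finite-size scaling (FSS). Following Milchev {\em et al}
\cite{MILCHEV} and Vi\~nals and Jasnow \cite{VINALS}, Wilding, M\"unkel and
Heermann \cite{WMH} proposed that the whole magnetisation distribution
depends on size and time only through $t^{1/2}/L$, and tested this by
simulation. They resolved the distribution into three parts: a `dynamic'
peak of configurations that are still coarsening, a central peak of
metastable strips, and a `saturation' peak of ordered configurations. The
first of these emptied on the time scale $L^2$, leaving about $35\%$ of the
weight in strips and the rest in the saturation peak. Exact FSS results
for correlation functions have since been obtained for the Ising chain
\cite{HENKEL}.

The second line concerns the final state at zero temperature. Spirin
{\em et al} \cite{SPIRIN} found numerically that a ground state is reached
in roughly two thirds of all runs. Barros {\em et al} \cite{BARROS} and
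Olejarz {\em et al} \cite{OLEJARZ} then identified the probabilities of the
various strips with wrapping probabilities of critical percolation. This
gives $0.339$ for strips along an axis and $0.042$ for long-lived tilted
strips, which leaves about $0.62$ for ordering on the time scale $L^2$. The
identification agrees very well with simulations, but is unproved.

The third line is mathematical. An isolated droplet of size $L$ is known
to disappear in a time of order $L^2$ \cite{FONTES,CAPUTO}, and smooth
droplets follow an anisotropic motion by curvature \cite{LST}. Fontes
{\em et al} \cite{FONTES} proved rapid ordering from independent spins with
a sufficiently strong bias, and Gheissari and Sly \cite{GS} have recently
extended this to all subcritical temperatures in two dimensions. These
arguments rely on the minority spins forming isolated droplets. For the
unbiased quench of the infinite lattice, every spin is known to flip
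infinitely often \cite{NNS}, and Camia {\em et al} \cite{CAMIA} showed that
the two uniform states recur in any fixed window. Those results give no
time scale. We know of no earlier proof that the unbiased system orders,
with non-vanishing probability, in a time $L^{2+o(1)}$.

In the present paper we supply such a proof at zero temperature. We show
that the time-averaged weight of the dynamic configurations vanishes once
$t\gg L^2\log^2L$, whatever the initial state. We also show that after a
quench the strips never carry appreciably more than half of the weight. The
saturation peak must take up the remainder. This yields bounds on the
scaled second moment and the cumulant ratio measured in \cite{WMH}, and the
inequality $x\ge\frac12$. We do not prove the opposite inequality.

\section{Background}
\label{sec:bg}

We place spins $\pm1$ on the unit cells of an $L\times L$ torus, with
$L\ge5$, and write $M$ for the magnetisation per spin. A {\em wall} is a
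unit edge between cells of opposite spin, and $E(\sigma)$ is the number of
walls in the configuration $\sigma$. Each spin is updated at rate one, so
that time is measured in Monte-Carlo steps. At an update it adopts the
majority sign of its four neighbours, a fair coin being tossed in case of a
tie.

Thus a cell with exactly two walls flips at rate $\frac12$, and we call it
{\em neutral}. A cell with three or four walls flips at rate $1$, and we
call it {\em unstable}. Other cells do not flip. Let $\sigma^c$ denote
$\sigma$ with the cell $c$ flipped. A neutral flip conserves $E$ and leaves
the cell neutral, whereas an unstable flip lowers $E$. The two
{\em saturated} configurations, with $E=0$ and $|M|=1$, are absorbing.

Far below the critical point, the ansatz of \cite{WMH} for the distribution
of $M$ takes the form
\begin{equation}
P_L(M,t)\simeq\tilde P(M,t^x/L).
\label{eq:ansatz}
\end{equation}
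With the Lifshitz-Cahn-Allen value of $x$, the scaling variable is
\[
z\equiv t^{1/2}/L .
\]
The distribution is commonly summarised by the scaled second moment and the
cumulant ratio,
\[
R_M^2(t)\equiv L^2\langle M^2\rangle,\qquad
G_L\equiv\frac32-\frac{\langle M^4\rangle}{2\langle M^2\rangle^2}.
\]
We shall not assume equation~\ref{eq:ansatz}.

One general result will be needed. Order the configurations spin by spin,
and call a probability law {\em positively associated} if any two
increasing functions have non-negative covariance. Harris \cite{HARRIS}
proved that a continuous-time Markov process on a finite partially ordered
set preserves this property, provided that it maps increasing functions to
increasing functions and jumps only between comparable states. Both
conditions hold here, since the update rule is monotone and changes one
spin at a time.

We call an initial law {\em admissible} if it is positively associated and
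invariant under rotation of the lattice by $\pi/2$. The law at every later
time is then admissible too. Independent spins of any density are
admissible, the infinite temperature state being a special case. By the
FKG inequality \cite{FKG}, so is the equilibrium Ising ferromagnet on the
torus at any positive temperature and in any uniform field.

\section{Method}
\label{sec:meth}

We first give a precise meaning to the three classes of configuration.
Orient each wall so that its plus cell lies on the left. Every lattice
vertex meets $0$, $2$ or $4$ walls, and we call a vertex with four walls a
{\em saddle}. Continue each wall by the wall that leaves its end point,
turning left if that point is a saddle. This partitions the walls into
closed {\em contours} on the torus.

Unroll a contour $\gamma$ of $\ell$ walls into the plane, where $\sigma$ is
extended periodically. It becomes a lattice path $(X_j)_{j\in\mathbb Z}$
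whose unit steps $\tau_j=X_j-X_{j-1}$ have period $\ell$. Successive steps
are never opposite. A sum over $j\in\gamma$ will mean a sum over one
period.

Fix an integer $K\ge2$ and put $n=KL$. To each wall $j$ we attach the
{\em arc} $X_j,\dots,X_{j+n}$, which may run round its contour several
times. There are exactly $E(\sigma)$ arcs. The deviation of an arc from its
chord is
\[
Y_{j,m}=X_{j+m}-X_j-\frac mn\,(X_{j+n}-X_j),\qquad 0\le m\le n .
\]
We call the arc {\em straight} if
\begin{equation}
|X_{j+n}-X_j|\ge n/2\qquad\mbox{and}\qquad\max_m|Y_{j,m}|\le L .
\label{eq:straight}
\end{equation}
A {\em strip configuration} is one that has a straight arc. Such an arc
extends over at least $K/2$ system lengths, in a direction which may be
tilted. A configuration that is neither saturated nor a strip
configuration is called {\em dynamic}.

Our results can now be stated. Throughout, $C$ denotes an absolute
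constant whose value may change from one formula to the next.

\begin{theorem}
\label{th:dyn}
For every initial law, every integer $K\ge2$ and every $t\ge1$,
\begin{equation}
\frac1t\int_0^t\Prob(\sigma_s\mbox{ is dynamic})\,ds\ \le\
C\left[\frac{K^4\sqrt{\log L\,\log(Lt)}}{z}+\frac{K^3}{L}\right].
\label{eq:dyn}
\end{equation}
\end{theorem}

\begin{theorem}
\label{th:sat}
For every admissible initial law, and in particular after a quench from
infinite temperature, one has for all $t>0$
\begin{equation}
\Prob\bigl(|M(t)|=1\bigr)\ \ge\
\frac12-C\left(\frac{\log L}{\min(z,L)}\right)^{1/5}.
\label{eq:sat}
\end{equation}
\end{theorem}

The obstacle to a direct proof is that contours collide and reconnect, so
that none of them can easily be followed in time. We work instead with the
probability distribution at a single instant. For a function $q\ge0$ on
configurations, define
\[
\nabla_cq(\sigma)=
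\begin{cases}
q(\sigma)-q(\sigma^c)&\mbox{if $c$ is neutral in $\sigma$},\\
q(\sigma)&\mbox{if $c$ is unstable in $\sigma$},\\
0&\mbox{otherwise},
\end{cases}
\]
and write
\[
\Gamma(q)=\sum_{\sigma,c}|\nabla_cq(\sigma)|,\qquad
[V]=\sum_\sigma q(\sigma)V(\sigma).
\]
The quantity $\Gamma$ measures the net currents that the dynamics would
produce from the weights $q$. We shall bound it above by the entropy
production, and below by the number of arcs that are not straight.

Several ingredients are borrowed. The description of corner flips as an
exclusion process along an interface is classical \cite{SPOHN,LST}. The use
of entropy production to compare distant parts of such a process follows
the two-block estimate of Guo, Papanicolaou and Varadhan \cite{GPV}. Caputo
{\em et al} \cite{CAPUTO} treated energy-lowering flips as a killing term,
and time-averaged coarsening bounds go back to Kohn and Otto \cite{KO},
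whose bounds run in the opposite direction. Finally, the idea of playing
horizontal against vertical strips through Harris's theorem appears, for a
fixed window, in \cite{CAMIA}.

\section{Analytical Studies}

\subsection{Entropy production and contour geometry}

Let $p_s$ be the law of $\sigma_s$. The total length of wall at late times
is not known, so we normalise by it, setting
\[
w(\sigma)=\frac1{\max(E(\sigma),1)},\qquad q_s=w\,p_s .
\]
With these weights $[E]\le1$.

\begin{lemma}
\label{lem:ent}
For every initial law and every $t\ge1$,
\[
\int_0^t\Gamma(q_s)\,ds\le C\sqrt{t\,\log L\,\log(Lt)} .
\]
\end{lemma}

\begin{proof}
By continuity in $p_0$ we may suppose that $p_0$, and hence $p_s$, is
strictly positive. Put
\[
H(s)=\sum_\sigma w\,p_s(\log p_s-1),\qquad
D(s)=\sum_{\sigma,c}\bigl(\nabla_c\sqrt{q_s}\,(\sigma)\bigr)^2 .
\]
Clearly $H\le0$. For a lower bound let $u(\sigma)=(2L^2)^{-E(\sigma)}$. The
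torus has $2L^2$ edges and the walls determine $\sigma$ up to a sign, so
$\sum_\sigma u\le2(1+1/(2L^2))^{2L^2}\le2e$. The inequality
$p\log(u/p)\le u-p$ gives $-p(\log p-1)\le pE\log(2L^2)+u$. Hence
\begin{equation}
-\log(2L^2)-2e\le H(s)\le0 .
\label{eq:H}
\end{equation}

Write $p=p_s(\sigma)$, $p^c=p_s(\sigma^c)$ and $w=w(\sigma)$, and let
$W(\sigma,c)$ be the flip rate. Every allowed flip has
$w(\sigma^c)\ge w$, and $\log p^c\le0$. The master equation therefore gives
\[
\frac{dH}{ds}=\sum_{\sigma,c}p\,W\bigl(w(\sigma^c)\log p^c-w\log p\bigr)
\le\sum_{\sigma,c}w\,p\,W\log\frac{p^c}{p}.
\]
The neutral terms may be symmetrised under
$\sigma\leftrightarrow\sigma^c$. Since
$(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$, they contribute
\[
-\frac14\sum_{\rm neutral}w\,(p-p^c)\log\frac p{p^c}
\le-\sum_{\rm neutral}w\,(\sqrt p-\sqrt{p^c})^2 .
\]
For the unstable terms we use
$p\log(p^c/p)\le(\lambda-1)p+e^{-\lambda}p^c$, valid for any $\lambda$,
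together with $\sum_{\sigma,c}p^c=L^2$. Adding the two contributions,
\begin{equation}
\frac{dH}{ds}+D(s)\le\lambda\sum_{\rm unstable}w\,p+e^{-\lambda}L^2 .
\label{eq:prod}
\end{equation}
The time integral of the last sum is the expected total of $1/E$ over all
unstable flips up to time $t$, with $E$ evaluated just before the flip.
Each such flip lowers $E$, and nothing raises it. The total is therefore at
most $\sum_{m=1}^{2L^2}1/m\le C\log L$. Choosing $\lambda=\log(L^2t)$ in
equation~\ref{eq:prod} and using equation~\ref{eq:H}, we obtain
\[
\int_0^tD(s)\,ds\le C\log L\,\log(Lt).
\]

Finally, at most $E(\sigma)$ cells have two or more walls. Factorising
$q-q^c=(\sqrt q-\sqrt{q^c})(\sqrt q+\sqrt{q^c})$ and applying the
Cauchy-Schwarz inequality gives $\Gamma(q_s)^2\le4D(s)[E]\le4D(s)$. A
second application, to the time integral, completes the proof.
\end{proof}

The next three lemmas are static. They hold for arbitrary weights
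$q\ge0$, and we abbreviate $\Gamma(q)$ to $\Gamma$.

A contour has a {\em corner} at $j$ if $\tau_j\perp\tau_{j+1}$. The walls
$j$ and $j+1$ are then two sides of a unique cell $c$, which is either
neutral or unstable. We call the corner {\em regular} if $c$ is neutral and
no vertex of $c$ is a saddle in $\sigma$ or in $\sigma^c$. In that case
flipping $c$ replaces the two walls by the other two sides of $c$, with no
reconnection. Its only effect on the contours is to interchange $\tau_j$
and $\tau_{j+1}$, and the new corner is again regular. Flipping is thus an
involution on the pairs (configuration, regular corner), and it preserves
the length of the contour.

All collisions between contours are contained in the irregular corners,
whose number we now bound.

\begin{lemma}
\label{lem:irr}
Let $S(\sigma)$ be the number of saddles and $I(\sigma)$ the number of
irregular corners. Then $[S]\le2\Gamma$ and $[I]\le21\Gamma$.
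\end{lemma}

\begin{proof}
Take a saddle of $\sigma$ as the origin. Move east to the next vertex
$(a,0)$ that meets a vertical wall. We have $1\le a<L$, because a closed
row of cells cannot contain exactly one vertical wall. Every vertex meets
an even number of walls, so all $a$ edges traversed are walls. Suppose that
a vertical wall at $(a,0)$ lies above this line. Otherwise we use the
mirror image of the following construction.

The cells $c_i=[i,i+1]\times[0,1]$, $0\le i<a$, have a common spin and each
has a wall below it. Let $\sigma^{(i)}$ be $\sigma$ with
$c_0,\dots,c_{i-1}$ flipped. In $\sigma^{(i)}$ the cell $c_i$ has walls on
its left and below, so it is neutral or unstable. For $i=a-1$ it also has a
wall on its right, and is unstable. If $m$ is the first index for which
$c_m$ is unstable in $\sigma^{(m)}$, then by telescoping
\begin{equation}
q(\sigma)=\sum_{i=0}^m\nabla_{c_i}q(\sigma^{(i)}).
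\label{eq:tel}
\end{equation}

The pair $(\sigma^{(i)},c_i)$ determines both the saddle and $\sigma$.
Indeed, in $\sigma^{(i)}$ none of $c_0,\dots,c_{i-1}$ has a wall below it.
The cell to the left of $c_0$ does have one, namely the western wall of the
saddle. That cell is therefore the first to the left of $c_i$ with a wall
below it, and this identifies $i$. Now sum equation~\ref{eq:tel} over all
configurations and saddles. Each term of $\Gamma$ is used at most twice,
once for the construction and once for its mirror image. Thus
$[S]\le2\Gamma$.

An unstable cell carries at most four corners, so unstable cells contribute
at most $4\Gamma$ to $[I]$. A neutral cell carries at most one corner. The
neutral pairs $(\sigma,c)$ for which $c$ touches a saddle of $\sigma$ have
total weight at most $4[S]\le8\Gamma$. For those in which $c$ touches a
saddle of $\sigma^c$ we use
$q(\sigma)\le q(\sigma^c)+|\nabla_cq(\sigma)|$, and obtain at most
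$9\Gamma$. The sum is $21\Gamma$.
\end{proof}

It follows that correlations between steps vary slowly with their
separation along a contour. For any function $h$ of two steps with
$|h|\le1$, define
\[
F_\gamma(k)=\sum_{j\in\gamma}h(\tau_j,\tau_{j+k}).
\]

\begin{lemma}
\label{lem:flat}
Let $k\ge1$, and let $\Lambda$ be a set of positive integers none of which
divides $k$. Then
\[
\Biggl|\Biggl[\sum_{\gamma:\ \ell(\gamma)\in\Lambda}
\bigl(F_\gamma(1)-F_\gamma(k)\bigr)\Biggr]\Biggr|\le43\,k\,\Gamma .
\]
\end{lemma}

\begin{proof}
For a contour of length $\ell\in\Lambda$, let
$\kappa\in\{1,\dots,\ell-1\}$ be the residue of $k$ modulo $\ell$. Then
$F_\gamma(k)=F_\gamma(\kappa)$. Writing
$F_\gamma(r-1)=\sum_jh(\tau_{j+1},\tau_{j+r})$ and telescoping, we find
\[
F_\gamma(1)-F_\gamma(k)=\sum_{j\in\gamma}g_j,\qquad
g_j=\sum_{r=2}^{\kappa}
\bigl(h(\tau_{j+1},\tau_{j+r})-h(\tau_j,\tau_{j+r})\bigr).
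\]
Here $|g_j|\le2k$, and $g_j=0$ unless there is a corner at $j$. By
Lemma~\ref{lem:irr} the irregular corners contribute at most $42k\Gamma$ in
absolute value.

Since $2\le r\le\ell-1$, the index $j+r$ differs from $j$ and $j+1$ modulo
$\ell$. Flipping a regular corner at $j$ therefore reverses the sign of
$g_j$. Pairing each regular corner with its image under the involution
turns their total contribution into
$\frac12\sum(q(\sigma)-q(\sigma^c))g_j$. This is at most $k\Gamma$ in
absolute value.
\end{proof}

\subsection{Finite-size-scaling results}
\label{sec:fss}

We begin with the dynamic configurations. Two choices of $h$ control the
two conditions in equation~\ref{eq:straight}.

\begin{lemma}
\label{lem:arcs}
The number $B(\sigma)$ of arcs that are not straight satisfies
\[
[B]\le C\left(K^4L\,\Gamma+\frac{K^3}{L}\,[E]\right).
\]
\end{lemma}

\begin{proof}
Call an arc {\em short} if $|X_{j+n}-X_j|<n/2$. Let $n_E,n_W,n_N,n_S$ count
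its steps in the four directions. A short arc has
$|n_E-n_W|+|n_N-n_S|<n/\sqrt2<3n/4$, so that
\[
\min(n_E,n_W)+\min(n_N,n_S)>n/8 .
\]
It therefore contains at least $n^2/256$ pairs of opposite steps.

Take $h(\tau,\tau')=1$ if $\tau'=-\tau$, and $h=0$ otherwise. Then
$F_\gamma(1)=0$, and $F_\gamma(k)=0$ whenever $\ell$ divides $k$.
Lemma~\ref{lem:flat} thus gives $[\sum_\gamma F_\gamma(k)]\le43k\Gamma$.
The number of opposite pairs, summed over all arcs, is
$\sum_{k=1}^{n-1}(n-k)\sum_\gamma F_\gamma(k)$. Consequently
\begin{equation}
[\mbox{number of short arcs}]\le256\cdot43\,n\,\Gamma .
\label{eq:short}
\end{equation}

A contour with $\ell<L$ cannot wind round the torus. It closes in the
plane, and all its arcs are short because $L\le n/2$. It remains to count
the {\em bent} arcs, by which we mean those that lie on contours with
$\ell\ge L$ and have $\max_m|Y_{j,m}|>L$.

Take $h(\tau,\tau')=\tau\cdot\tau'$ and fix $m$. We have
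$Y_{j,m}=\sum_{r=1}^nb_r\tau_{j+r}$, where $b_r=1-m/n$ for $r\le m$ and
$b_r=-m/n$ for $r>m$. Since $\sum_rb_r=0$,
\[
\sum_{j\in\gamma}|Y_{j,m}|^2=\sum_{r,r'=1}^nb_rb_{r'}
\bigl(F_\gamma(|r-r'|)-F_\gamma(1)\bigr).
\]
If $\ell\ge L$, there are at most $nK$ pairs $(r,r')$ for which $\ell$
divides $r-r'$, the diagonal included. Each contributes at most $\ell$,
because $|b_r|\le1$ and $0\le F_\gamma(1)\le F_\gamma(0)=\ell$. To the
remaining terms we apply Lemma~\ref{lem:flat} for each $(r,r')$, with
$k=|r-r'|$ and $\Lambda=\{\ell\ge L:\ell\nmid k\}$. Summing also over
$m=1,\dots,n$, we obtain
\[
\Biggl[\sum_{\gamma:\ \ell\ge L}\ \sum_{j\in\gamma}\sum_{m=1}^n
|Y_{j,m}|^2\Biggr]\le43\,n^4\Gamma+n^2K\,[E].
\]
Now $Y_{j,0}=0$ and $|Y_{j,m}-Y_{j,m-1}|\le2$. A bent arc therefore has
$|Y_{j,m}|\ge L/2$ for at least $L/4$ values of $m$, and contributes at
least $L^3/16$ to the sum. With $n=KL$ this gives
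\[
[\mbox{number of bent arcs}]\le16\bigl(43K^4L\,\Gamma+K^3[E]/L\bigr).
\]
Adding equation~\ref{eq:short} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dyn}]
A dynamic configuration has $B=E>0$, so that $wB=1$. With the weights
$q=q_s$, Lemma~\ref{lem:arcs} yields
\[
\Prob(\sigma_s\mbox{ is dynamic})\le[B]\le
C\bigl(K^4L\,\Gamma(q_s)+K^3/L\bigr).
\]
Averaging over $0\le s\le t$ and applying Lemma~\ref{lem:ent} gives
equation~\ref{eq:dyn}.
\end{proof}

We come next to the strips. A strip configuration lets plus spins connect
over long distances in essentially one direction only. Positive
association limits how often this can happen.

\begin{lemma}
\label{lem:strip}
Under any admissible law, the strip configurations have probability at
most $\frac12+48/K$.
\end{lemma}

\begin{proof}
We may suppose that $K>96$. A {\em plus path} is a continuous path in the
plane lying in the interior of the union of the closed plus cells. It never
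meets a wall. Let $\Theta(\sigma)$ be the set of directions, modulo $\pi$,
of those line segments of length at least $n/2$ that are shadowed by a plus
path. By this we mean that the path stays within $2L$ of the segment, and
that its two ends lie within $2L$ of the respective ends of the segment.
The set $\Theta(\sigma)$ increases with $\sigma$.

In each strip configuration choose one straight arc, and let $\theta$ be
the direction of its chord. Displacing the arc slightly to its left
produces a plus path. This is so even at saddles, where the contour turns
left and the displaced path stays inside one plus cell. Hence
$\theta\in\Theta(\sigma)$. We claim that
\begin{equation}
\Theta(\sigma)\subset[\theta-\alpha,\theta+\alpha],\qquad\alpha=12\pi/K .
\label{eq:angle}
\end{equation}

To see this, take a shadowed segment making an angle $\psi\in[0,\pi/2]$
with the chord, and suppose that $\sin\psi>24/K$. Translate the segment and
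its plus path by a vector of $L\mathbb Z^2$, so that the midpoints of
segment and chord lie within $L$ of each other. Then shift the segment
alone until the midpoints coincide. The arc and the plus path now shadow
their respective segments to within $3L$.

Draw a band of half-width $3L$ about the line of each segment. Each path
stays in its own band. Its ends lie on opposite sides of the other band,
since $(n/4)\sin\psi-3L>3L$. The two paths therefore cross the
parallelogram common to the bands, one between each pair of opposite sides,
and must intersect. A plus path cannot meet a wall, so in fact
$\sin\psi\le24/K$. As $\psi\le\frac\pi2\sin\psi$, equation~\ref{eq:angle}
follows.

For an angle $\phi$, let $A$ and $A'$ be the events that $\Theta(\sigma)$
meets $[\phi,\phi+\frac\pi2)$ and $[\phi+\frac\pi2,\phi+\pi)$ respectively.
Both are increasing, and by rotation invariance they have the same
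probability $v$. Positive association gives
\[
\Prob(\mbox{exactly one of $A$, $A'$ occurs})
=2v-2\,\Prob(A\cap A')\le2v(1-v)\le\tfrac12 .
\]
Every strip configuration belongs to at least one of the two events. By
equation~\ref{eq:angle}, it can belong to both only if $\theta$ is within
$\alpha$ of $\phi$ or of $\phi+\frac\pi2$, modulo $\pi$. For a given
configuration this holds for a fraction $4\alpha/\pi=48/K$ of the angles
$\phi\in[0,\pi)$. Averaging over $\phi$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sat}]
The probability of saturation is non-decreasing in time, so it suffices to
treat $z\le L$, that is $t\le L^4$. We may also suppose that $z>\log L$,
the bound being otherwise trivial for $C\ge\frac12$. By Harris's theorem,
Lemma~\ref{lem:strip} applies at every time. Thus for all $s\le t$,
\[
\Prob(|M(t)|=1)\ge\Prob(|M(s)|=1)\ge
\frac12-\frac{48}K-\Prob(\sigma_s\mbox{ is dynamic}).
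\]
Average over $s$ and apply Theorem~\ref{th:dyn}, noting that
$\log(Lt)\le5\log L$ and $1/L\le1/z$. The result is
\[
\Prob(|M(t)|=1)\ge\frac12-\frac{48}K-\frac{CK^4\log L}{z}.
\]
The choice $K=\lceil(z/\log L)^{1/5}\rceil$ gives equation~\ref{eq:sat}.
\end{proof}

Two examples show how little room the hypotheses leave for improvement.
First, the weight $\frac12$ cannot be raised. Give probability $\frac14$ to
each saturated state, and spread the remaining $\frac12$ uniformly over the
configurations consisting of one horizontal or vertical plus band of width
$\lfloor L/2\rfloor$. All these states are frozen, and distinct bands are
incomparable. On this support, a non-trivial increasing event consists of
the plus state and some set of bands. If two such sets have weights $a$ and
$b$ and their intersection has weight $y$, then $a+b\le\frac12+y$. Hence
\[
(\tfrac14+a)(\tfrac14+b)\le\tfrac14(1+y)^2\le\tfrac14+y .
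\]
The law is therefore admissible, and its saturation probability is
$\frac12$ at all times.

Secondly, the power $L^2$ cannot be lowered. For even $L$, divide the torus
into four equal squares and give each an independent fair sign. This law is
admissible, and with probability $\frac78$ both signs are present. By
monotonicity each sign then survives at least as long as an isolated square
of that sign in a sea of the other. Theorem~2 of \cite{CAPUTO} states that
such a square, of side $2r+1$, survives for a time at least $c_0r^2$ except
with probability exponentially small in $r$, where $c_0>0$ is a constant.
For a sufficiently small fixed $z$, the saturation probability is therefore
at most $\frac18+o(1)$.

\subsection{The scaled second moment and the growth exponent}

Since $|M|\le1$, we have $\langle M^2\rangle\ge\Prob(|M|=1)$ and
$\langle M^4\rangle\le\langle M^2\rangle$. The latter inequality gives
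$G_L\ge\frac32-1/(2\langle M^2\rangle)$. For any admissible initial state,
Theorem~\ref{th:sat} thus implies that
\begin{equation}
R_M^2(t)\ge\bigl(\tfrac12-o(1)\bigr)L^2,\qquad G_L\ge\tfrac12-o(1)
\label{eq:moments}
\end{equation}
whenever $L\to\infty$ and $t/(L\log L)^2\to\infty$. By such times the domain
size $R_M$, which equals one in the infinite temperature state, is
comparable with the size of the system.

The consequence for the growth exponent is as follows. Suppose that
equation~\ref{eq:ansatz} holds for some $x>0$, in the sense that for each
$\zeta>0$ the law of $M$ at time $t=(\zeta L)^{1/x}$ converges weakly to a
limit $\tilde P(\cdot,\zeta)$ as $L\to\infty$. Suppose also that this limit
concentrates at $M=0$ as $\zeta\to0$, as it must if it is to describe
ordering from a disordered state. If $x<\frac12$, then at fixed $\zeta$ the
variable $z$ grows as a positive power of $L$. The set $\{-1,1\}$ is
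closed, so Theorem~\ref{th:sat} would give it weight at least $\frac12$
under $\tilde P(\cdot,\zeta)$ for every $\zeta>0$. This is a contradiction,
and hence
\[
x\ge\tfrac12 .
\]

\section{Discussion}

We have shown that the unbiased zero-temperature quench of the square
lattice reaches complete order with probability at least $\frac12-o(1)$
once $t\gg L^2\log^2L$. The saturation peak observed by Wilding, M\"unkel
and Heermann \cite{WMH} is thereby derived from the microscopic dynamics,
at values of their scaling variable that need only be large compared with
$\log L$. The bound $\frac12$ may be compared with their measured weight of
about $0.65$, and with the value $0.62$ predicted from percolation.
Likewise, equation~\ref{eq:moments} is consistent with their plateau
$G_L\approx0.8$. The first example of section~\ref{sec:fss} shows that a
larger constant would require some property of the initial state beyond
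association and symmetry.

The limits of the result should be kept in view. We have not proved that
the scaling function $\tilde P$ exists, nor that strips retain a positive
weight after a quench from infinite temperature. Nor have we proved that
this particular quench needs a time of order $L^2$: the power is shown to
be optimal only within the admissible class. The logarithms come entirely
from Lemma~\ref{lem:ent}, and we do not know whether they can be removed.

Our argument is also specific to zero temperature, whereas most of the
simulations of \cite{WMH} were made at $T\approx0.44T_c$. A Glauber update
at temperature $T$ can be coupled to differ from the zero-temperature rule
with probability at most $e^{-4J/k_BT}$. Equation~\ref{eq:sat} therefore
persists with an additional error $L^2t\,e^{-4J/k_BT}$, which covers
temperatures up to a small multiple of $J/(k_B\log L)$. At a fixed positive
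temperature the number of walls is no longer monotone, and thermal
droplets create contours throughout the bulk. A version of
Lemma~\ref{lem:flat} for coarse-grained interfaces would be the natural
first step towards that case.

\end{document}
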